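\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Berg}{Berg}
\DeclareMathOperator{\eu}{eu}
\newcommand{\PBerg}{\overline{\Berg}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Positivity of the $g$-polynomial of a matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}
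\subjclass{05B35 (14T15 52B45)}

\begin{document}

\begin{abstract}
Speyer conjectured that the $g$-polynomial of every matroid has nonnegative coefficients.
We prove this conjecture, and with it his $f$-vector conjecture for matroidal decompositions and tropical linear spaces.
For a connected matroid $M$, we show that the coefficients of $g_M(t)$ are dimensions of local cohomology groups of the conormal fan,
that $g_M(t)=t+t(1+t)p_M(t)$ where $p_M$ also has nonnegative coefficients,
and that no coefficient increases on passing to a connected minor.
The main tool is a vanishing theorem for Bergman fans, which we derive from the Hodge index theorem by a discrete Bochner formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $M$ be a matroid of rank $r$ on a set $E$ of size $n$. We write $M^\perp$ for its dual and $c(M)$ for its number of connected components.
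For $S\subseteq E$, let $e_S\in\RR^E$ be the indicator vector of $S$.
The \newword{base polytope} $\Delta(M)$ is the convex hull of the indicator vectors of the bases; it has dimension $n-c(M)$.
A \newword{matroidal decomposition} of $\Delta(M)$ is a polyhedral subdivision whose faces are all base polytopes. A face is \newword{interior} if it does not lie in the boundary of $\Delta(M)$.
For the uniform matroid $\mathrm U_{r,n}$, the interior faces of a regular decomposition correspond to the bounded faces of a tropical linear space.
Speyer \cite{Spe08} proposed the following bound on their number.

\begin{conj}\label{fConj}
Let $0<r<n$. A matroidal decomposition of $\Delta(\mathrm U_{r,n})$ has at most
$\frac{(n-i-1)!}{(r-i)!\,(n-r-i)!\,(i-1)!}$ interior faces of dimension $n-i$.
These bounds are all attained exactly when every interior face is the polytope of a direct sum of series-parallel matroids.
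\end{conj}

To attack it he introduced a polynomial invariant $g_M(t)=\sum_i g_i(M)t^i$ \cite{Spe09}, which Fink and Speyer \cite{FS} studied for arbitrary matroids.
We recall its definition in Section~\ref{EulerSection}.
It is zero if $M$ has a loop or coloop, is $1$ for the empty matroid, and is multiplicative under direct sums.
It is \newword{covaluative}: if the interior faces of a matroidal decomposition of $\Delta(M)$ are the $\Delta(M_j)$, then
\begin{equation}\label{covaluative}
g_M(t)=\sum_j g_{M_j}(t).
\end{equation}
The coefficient $g_1(M)$ is Crapo's $\beta$-invariant, series-parallel matroids have $g_M(t)=t$, and $g_i(\mathrm U_{r,n})$ is the bound in Conjecture~\ref{fConj}.
Consequently Conjecture~\ref{fConj} is implied by:

\begin{conj}\label{gConj}
The polynomial $g_M(t)$ has nonnegative coefficients for every matroid $M$.
\end{conj}

Speyer \cite{Spe09} proved Conjecture~\ref{gConj} for matroids realizable over $\CC$, using Kawamata--Viehweg vanishing.
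Fink, Shaw and Speyer \cite[Theorem 1.5]{FSS} reduced it to the nonnegativity of the top coefficient $\omega(M)=g_r(M)$ for all minors, under the hypothesis that $M/F$ is connected for every proper flat $F$.
The inequality $\omega\ge0$ was then proved by Berget and Fink \cite{BF}, and again by Eur, Fink and Larson \cite{EFL}.
The deduction of Conjecture~\ref{fConj} in \cite{BF} relied on an early version of \cite{FSS} that omitted the connectedness hypothesis, so both conjectures remained open; see the discussion in \cite{GX}.
Conjecture~\ref{gConj} is also known for sparse paving matroids by Ferroni and Schr\"oter \cite{FSc}, for rank at most three by Larson (see \cite{GX}), for paving matroids by Wang \cite{WangPaving}, and for split matroids by Gao and Xie \cite{GX}.

\subsection{Main results}
Our first result removes all of these hypotheses.

\begin{theorem}\label{Main}
For every matroid $M$, all coefficients of $g_M(t)$ are nonnegative.
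\end{theorem}

We prove this by identifying the coefficients as dimensions.
Put $V=\RR^E/\RR e_E$. For $I\subseteq E$, let $\sigma_I\subseteq V$ be the cone generated by the $e_{\{i\}}$ with $i\in I$.
For $M$ without loops or coloops, let
\[ Y_M=\PBerg(M)\times\PBerg(M^\perp)\subset V\times V \]
be the product of the Bergman fans of $M$ and $M^\perp$. This is the support of the \newword{conormal fan} of \cite{ADH}, and it has dimension $n-2$.
Given $v\in V$, put
\[ Z_I=\{(z,w)\in Y_M : z+w\in v+\sigma_I\}. \]
All homology and cohomology groups have real coefficients.

\begin{theorem}\label{Homological}
Let $M$ be connected with $n\ge2$, and let $v$ be a generic rational vector.
For every $I\subsetneq E$, we have $H^q(Y_M,Y_M\setminus Z_I)=0$ unless $q=n-2$. Moreover,
\[ g_M(t)=\sum_{I\subsetneq E}\dim H^{n-2}(Y_M,Y_M\setminus Z_I)\; t^{|I|}. \]
\end{theorem}

These cohomology groups form a complex that is exact except in one place, which gives a stronger form of positivity.

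\begin{theorem}\label{Strong}
If $M$ is connected with $n\ge2$, then $g_M(t)=t+t(1+t)\,p_M(t)$ for a polynomial $p_M(t)\in\ZZ_{\ge0}[t]$.
\end{theorem}

For instance, $g_2(M)\ge\beta(M)-1$. We also obtain a strengthening of Conjecture~\ref{fConj}, which is the last sentence below in the case $M=\mathrm U_{r,n}$.

\begin{cor}\label{fVector}
Let $M$ be connected with $n\ge2$, and let $f_i$ be the number of interior faces of dimension $n-i$ in a matroidal decomposition of $\Delta(M)$. Then
\[ g_M(t)-\sum_i f_it^i\in(1+t)\,\ZZ_{\ge0}[t]. \]
In particular $f_i\le g_i(M)$, with equality for all $i$ exactly when every interior face is the polytope of a direct sum of series-parallel matroids.
\end{cor}

Our last result extends to all coefficients, as an inequality, the recursion $\beta(M)=\beta(M/e)+\beta(M\setminus e)$.
For split matroids with both minors connected, it follows from the identity of \cite{GX}; see also \cite{WangPaving}.
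Put $g^{\mathrm{conn}}_N=g_N$ if $N$ is connected, and $g^{\mathrm{conn}}_N=0$ otherwise. We compare polynomials coefficientwise.

\begin{theorem}\label{DelCon}
If $M$ is connected with $n\ge3$, and $e\in E$, then $g_M\ge g^{\mathrm{conn}}_{M/e}+g^{\mathrm{conn}}_{M\setminus e}$.
Consequently $g_M\ge g_N$ for every nonempty connected minor $N$ of $M$.
\end{theorem}

The proofs do not use the inequality $\omega\ge0$, and so give another proof of it.
Their one deep input is the Hodge index theorem for Bergman fans \cite{AHK,ADH}, recalled in Section~\ref{HodgeSection}.
In Section~\ref{BochnerSection} we show that a nonzero cohomology class gives a nonzero tropical differential form that is annihilated by certain linear functions.
That argument is a version of Garland's method \cite{Garland}, and its last step is modelled on the generic vanishing theorem of Green and Lazarsfeld \cite{GL}.
In Section~\ref{BinomialSection} we show by taking residues that no such form exists in low degree.
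Section~\ref{VanishingSection} combines these two facts into a vanishing theorem.
Section~\ref{EulerSection} expresses $g_M$ in terms of Euler characteristics. There we follow Wang \cite{WangGW,WangPos}, who introduced the use of a $K$-theoretic fan displacement rule to turn such positivity problems into topological ones.
The results above are proved in Sections~\ref{ProofSection} and~\ref{DelConSection}.

\section{Bergman fans and the Hodge index theorem}\label{HodgeSection}

\subsection{Bergman fans}
Let $N$ be a matroid on a set $G$, and let $z\in\RR^G$. The distinct sets $\{i:z_i\ge s\}$, for $s\in\RR$, form a chain $\emptyset=S_0\subsetneq\cdots\subsetneq S_k=G$ of \newword{level sets}. Put
\[ \gr^z(N)=\bigoplus_j\, (N|S_j)/S_{j-1}. \]
An element $i$ is a loop of $\gr^z(N)$ exactly when $i\in\cl_N\{j:z_j>z_i\}$, and we have $\gr^z(N)^\perp=\gr^{-z}(N^\perp)$.

Suppose now that $N$ is loop-free. The \newword{Bergman fan} $\Berg(N)$ is the set of $z\in\RR^G$ whose level sets are all flats; equivalently, $\gr^z(N)$ is loop-free.
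It has dimension $\rank N$, and it is closed under coordinatewise minimum and under adding multiples of $e_G$.
We write $\PBerg(N)$ for its image in $\RR^G/\RR e_G$. Note that $\Berg(N_1\oplus N_2)=\Berg(N_1)\times\Berg(N_2)$.

We will use two kinds of simplicial fan. The \newword{flag fan} $\Phi(N)$ has a ray $e_F$ for each nonempty flat $F$, including $F=G$, and a cone for each chain of such flats.
Thus $\Berg(N)$ is the union of the sets $\kappa+\RR e_G$, as $\kappa$ ranges over the maximal cones of $\Phi(N)$.
A \newword{model} of $\Berg(N)$ is a fan with support $\Berg(N)$ that is a subfan of a complete projective unimodular fan refining the arrangement of hyperplanes $z_i=z_j$ and $z_i=0$.
By the toric Chow lemma and toric resolution of singularities, there are models that also refine any given finite arrangement of rational hyperplanes.

We identify a ray with its primitive generator, and a cone with its set of rays.
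The \newword{link} of a cone $\eta$ is the set of rays $\rho\notin\eta$ such that $\eta\cup\{\rho\}$ is a cone.

\subsection{The Chow ring}
Let $\Sigma$ be a model of $\Berg(N)$, and put $d=\rank N$.
The real \newword{Chow ring} $A^\bullet(\Sigma)$ has a generator $x_\rho$ for each ray.
For a set $\sigma$ of rays put $x_\sigma=\prod_{\rho\in\sigma}x_\rho$, and for a function $f$ on the rays put $[f]=\sum_\rho f(\rho)x_\rho$.
The relations are $x_\sigma=0$ when $\sigma$ is not a cone, and $[\ell]=0$ when $\ell$ is linear.

\begin{theorem}[{\cite{AHK}, \cite[Theorem 1.6]{ADH}}]\label{Hodge}
There are a linear map $\deg:A^d(\Sigma)\to\RR$ and a class $h\in A^1(\Sigma)$ with the following properties.
\begin{enumerate}
\item For every cone $\sigma$, we have $\deg(x_\sigma h^{d-|\sigma|})>0$.
\item Let $\eta$ be a cone with $|\eta|\le d-2$, and let $u=\sum f(\rho)x_\rho$, where $\rho$ runs over the link of $\eta$.
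If $\deg(x_\eta u\,h^{d-|\eta|-1})=0$, then $\deg(x_\eta u^2h^{d-|\eta|-2})\le0$.
Equality holds only if $f$ is the restriction to the link of a linear function vanishing on $\eta$.
\end{enumerate}
\end{theorem}

Here $h$ is the class of a strictly convex function, and (1) and (2) are the Hodge--Riemann relations in degrees $0$ and $1$ for the stars of $\Sigma$.
In the language of \cite{ADH}, they hold because $\Sigma$ is a Lefschetz fan.
Indeed, its support is $\Berg(N)\cong\PBerg(N\oplus\mathrm U_{1,1})$, which carries a Lefschetz fan by \cite{AHK}.
By \cite[Theorem 1.6]{ADH}, among simplicial fans admitting a strictly convex function, the Lefschetz property depends only on the support.

If $\phi:\RR^G\to\RR$ is convex and is linear on each cone of $\Sigma$, then for every cone $\sigma$ with $|\sigma|<d$ we have
\begin{equation}\label{nef}
\deg\big(x_\sigma[\phi]\,h^{d-|\sigma|-1}\big)\ge0 .
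\end{equation}
To see this, subtract a linear function so that $\phi$ is nonnegative and vanishes on $\sigma$, and apply (1).

\section{Forms and a Bochner formula}\label{BochnerSection}

Let $\Sigma$ be any simplicial fan, and order its rays, so that each cone is a tuple.
A \newword{cochain of degree $q$} is an alternating real function $\gamma$ on $q$-tuples of rays which is zero unless the rays form a $q$-dimensional cone. A cochain of degree $0$ is a scalar.
For a function $f$ on the rays, define a cochain $f\wedge\gamma$ of degree $q+1$ by its values on cones:
\[ (f\wedge\gamma)(\rho_0,\dots,\rho_q)=\sum_{i=0}^q(-1)^if(\rho_i)\,\gamma(\rho_0,\dots,\widehat{\rho_i},\dots,\rho_q). \]
We say that $f$ \newword{annihilates} $\gamma$ if $f\wedge\gamma=0$.
We call $\gamma$ a \newword{$q$-form} if, for each $(q-1)$-dimensional cone $\eta$, there is a linear function $\lambda_\eta$ vanishing on $\eta$ such that
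\[ \gamma(\rho,\eta)=\lambda_\eta(\rho)\quad\text{for all $\rho$ in the link of $\eta$.} \]
Forms on Bergman fans are closely related to the Orlik--Solomon algebra \cite{Zharkov}, but we will work directly from the definition.

For the rest of this section, $\Sigma$ is a model of $\Berg(N)$ and $0\le q\le d-1$.
For $y\in A^{q+1}(\Sigma)$ we abbreviate $\deg(y\,h^{d-q-1})$ to $\langle y\rangle$.
The letters $\eta$, $\sigma$, $\tau$ denote cones of dimensions $q-1$, $q$, $q+1$ respectively.
Given a cochain $\gamma$ of degree $q$, put $u_\eta=\sum_\rho\gamma(\rho,\eta)x_\rho$.
We write $f^\sigma$ for $\prod_{\rho\in\sigma}f(\rho)$.

\begin{lemma}[Bochner formula]\label{Bochner}
Let $R$ be a set of rays, and let $\gamma$ be a cochain of degree $q$ supported on cones contained in $R$. If the function $f$ is positive on $R$, then
\begin{multline}\label{BochnerEq}
\sum_{\tau\subseteq R}\frac{(f\wedge\gamma)(\tau)^2}{f^\tau}\langle x_\tau\rangle
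+\sum_{\sigma\subseteq R}\frac{\gamma(\sigma)^2}{f^\sigma}\sum_{\rho\notin R}f(\rho)\langle x_\sigma x_\rho\rangle\\
=\sum_{\sigma\subseteq R}\frac{\gamma(\sigma)^2}{f^\sigma}\big\langle x_\sigma[f]\big\rangle
-\sum_{\eta\subseteq R}\frac{\langle x_\eta u_\eta^2\rangle}{f^\eta}.
\end{multline}
\end{lemma}

\begin{proof}
Expand the square in the first sum. If $\tau=(\rho,\rho',\eta)$, then $(f\wedge\gamma)(\tau)$ begins with the terms $f(\rho)\gamma(\rho',\eta)-f(\rho')\gamma(\rho,\eta)$. Hence the first sum equals
\[ \sum_{\sigma\subseteq R}\frac{\gamma(\sigma)^2}{f^\sigma}\sum_{\rho\in R\setminus\sigma}f(\rho)\langle x_\sigma x_\rho\rangle
-\sum_{\eta\subseteq R}\frac1{f^\eta}\sum_{\rho\ne\rho'}\gamma(\rho,\eta)\gamma(\rho',\eta)\langle x_\eta x_\rho x_{\rho'}\rangle , \]
where the last sum is over ordered pairs. Writing $\sigma=\eta\cup\{\rho\}$, we also have
\[ \sum_{\sigma\subseteq R}\frac{\gamma(\sigma)^2}{f^\sigma}\sum_{\rho\in\sigma}f(\rho)\langle x_\sigma x_\rho\rangle
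-\sum_{\eta\subseteq R}\frac1{f^\eta}\sum_\rho\gamma(\rho,\eta)^2\langle x_\eta x_\rho^2\rangle=0. \]
Adding these two expressions to the second sum in \eqref{BochnerEq} gives the right hand side.
\end{proof}

A polyhedron is \newword{pointed} if it contains no line. We use the convention that $\widetilde H^{-1}(X)$ is nonzero exactly when $X$ is empty.

\begin{prop}\label{Harmonic}
Let $\pi:\RR^G\to W$ be a rational linear map, let $C\subset W$ be a pointed rational polyhedral cone, and let $0\le q\le d-1$.
If $\widetilde H^{q-1}(\Berg(N)\setminus\pi^{-1}C)\ne0$, then some model of $\Berg(N)$ carries a nonzero $q$-form that is annihilated by $\ell\circ\pi$ for every $\ell\in W^\vee$.
\end{prop}

\begin{proof}
Write $C=\{\ell_1\le0,\dots,\ell_m\le0\}$ with the $\ell_i$ rational, and put $\phi=\max(0,\ell_1,\dots,\ell_m)\circ\pi$.
This is a nonnegative convex function with zero set $\pi^{-1}C$.
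Choose a model $\Sigma$ on whose cones $\phi$ is linear, and let $R$ be the set of rays on which $\phi$ is positive.
Shrinking the coefficients of the other rays to zero shows that $\Berg(N)\setminus\pi^{-1}C$ is homotopy equivalent to the simplicial complex $K$ of cones contained in $R$.

The cochains of degree $q$ supported on $K$ are the reduced simplicial $(q-1)$-cochains of $K$.
Since $\phi$ vanishes on rays outside $R$, the operator $\phi\wedge{}$ preserves the property of being supported on $K$.
After dividing the value on each cone $\sigma$ by $\phi^\sigma$, it becomes the simplicial coboundary.
Give the cochains of degree $q$ supported on $K$ the inner product
\[ (\gamma,\gamma')=\sum_{\sigma\subseteq R}\gamma(\sigma)\gamma'(\sigma)\,\deg(x_\sigma h^{d-q})/\phi^\sigma, \]
which is positive definite by Theorem~\ref{Hodge}(1).
By hypothesis, there is a nonzero such cochain $\gamma$ which satisfies $\phi\wedge\gamma=0$ and is orthogonal to all coboundaries.
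Pairing $\gamma$ with the coboundary of the cochain supported on a single cone $\eta\subseteq R$ gives $\deg(x_\eta u_\eta h^{d-q})=0$.
So $\langle x_\eta u_\eta^2\rangle\le0$ by Theorem~\ref{Hodge}(2).

Apply Lemma~\ref{Bochner} with $f=\phi$. The left hand side is zero. Every term on the right is nonnegative, by \eqref{nef} and the previous inequality. Therefore
\begin{equation}\label{BothVanish}
\gamma(\sigma)^2\big\langle x_\sigma[\phi]\big\rangle=0\quad\text{and}\quad\langle x_\eta u_\eta^2\rangle=0\qquad\text{for all }\sigma,\eta\subseteq R.
\end{equation}
For $\eta\not\subseteq R$ we have $\gamma(\,\cdot\,,\eta)=0$. So the equality case of Theorem~\ref{Hodge}(2) shows that $\gamma$ is a $q$-form.

Now let $\ell\in W^\vee$ be nonnegative on $C$, and put $f=\phi+\varepsilon\,\ell\circ\pi$.
For small $\varepsilon>0$, this function is positive on $R$. It is nonnegative on the other rays, because they lie in $\pi^{-1}C$.
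Apply Lemma~\ref{Bochner} again. Since $[f]=[\phi]$, the right hand side is zero by \eqref{BothVanish}.
Every term on the left is nonnegative, and so is zero.
The first sum shows that $(f\wedge\gamma)(\tau)=0$ when $\tau\subseteq R$.
The second shows the same when $\tau$ has exactly one ray $\rho$ outside $R$, since then $(f\wedge\gamma)(\tau)=\pm f(\rho)\gamma(\tau\setminus\rho)$.
When $\tau$ has two or more rays outside $R$ there is nothing to check.
Thus $f\wedge\gamma=0$, and hence $(\ell\circ\pi)\wedge\gamma=0$.
As $C$ is pointed, the functions $\ell$ that are nonnegative on $C$ span $W^\vee$.
\end{proof}

\section{Forms annihilated by binomials}\label{BinomialSection}

Throughout this section, $N$ is a loop-free matroid on $G$.

\subsection{Passing to the flag fan}

\begin{lemma}\label{Coarsen}
Suppose that a model $\Sigma$ of $\Berg(N)$ carries a nonzero $q$-form $\gamma$. Then $\Phi(N)$ carries a nonzero $q$-form $\gamma'$ that is annihilated by every linear function annihilating $\gamma$.
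\end{lemma}

\begin{proof}
The case $q=0$ is clear, so let $q\geq1$.
For each cone $\tau$ of $\Sigma$, let $\gamma_\tau$ be the alternating $q$-linear form on $\Span\tau$ that agrees with $\gamma$ on the rays of $\tau$.
If a linear function $\ell$ annihilates $\gamma$, then $\ell\wedge\gamma_\tau=0$ in the usual sense.

Let $\kappa$ be a convex cone that is a union of cones of $\Sigma$. We claim that all cones $\tau\subseteq\kappa$ of full dimension in $\kappa$ give the same form $\gamma_\tau$.
It suffices to compare two of them, $\tau$ and $\tau'$, sharing a facet.
For a $(q-1)$-dimensional face $\eta$ of this facet, the linear functions $\gamma_\tau(\,\cdot\,,\eta)$ and $\gamma_{\tau'}(\,\cdot\,,\eta)$ both equal $\lambda_\eta$ on $\Span\kappa$.
The products $y\wedge\eta$, for such $\eta$ and for $y\in\Span\kappa$, span $\bigwedge^q\Span\kappa$. This proves the claim.
Call the common form $\gamma_\kappa$; it restricts to $\gamma_\tau$ for every cone $\tau\subseteq\kappa$ of $\Sigma$.

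Each cone $\kappa$ of $\Phi(N)$ is a union of cones of $\Sigma$.
When $\dim\kappa=q$, define $\gamma'(\kappa)$ by evaluating $\gamma_\kappa$ on the rays of $\kappa$.
Then $\gamma'$ is annihilated by the required functions.
It is nonzero because each cone of $\Sigma$ lies in $\kappa+\RR e_G$ for some maximal cone $\kappa$ of $\Phi(N)$, and $\gamma_{\kappa+\RR e_G}=\gamma_\kappa$.

Finally, let $\kappa\in\Phi(N)$ have dimension $q-1$, and choose a cone $\eta\subseteq\kappa$ of $\Sigma$ of the same dimension.
The wedge product of the rays of $\kappa$ is a constant $k$ times that of the rays of $\eta$.
If $e_F$ is in the link of $\kappa$, then $\kappa+\RR_{\ge0}e_F$ contains a $q$-dimensional cone of $\Sigma$ having $\eta$ as a face.
Hence $\gamma'(e_F,\kappa)=k\lambda_\eta(e_F)$, and $\gamma'$ is a form.
\end{proof}

\subsection{Residues}
Let $\gamma$ be a $q$-form on $\Phi(N)$, with $q\ge1$. We write its values as $\gamma(F_1,\dots,F_q)$, for chains of nonempty flats $F_1\subsetneq\cdots\subsetneq F_q$.
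A \newword{point} is a flat of rank $1$. Every flat $F$ is partitioned by its points, so $e_F=\sum_{P\subseteq F}e_P$.
Applying $\lambda_\eta$ with $\eta=(F_2,\dots,F_q)$ to $e_{F_1}$ and to $e_{F_2}$ gives
\begin{align}
\gamma(F_1,F_2,\dots,F_q)&=\sum_{P\subseteq F_1}\gamma(P,F_2,\dots,F_q),\label{R1}\\
0&=\sum_{P\subseteq F_2}\gamma(P,F_2,\dots,F_q)\qquad\text{if }q\ge2.\label{R2}
\end{align}
The \newword{residue} of $\gamma$ at a point $P$ is the $(q-1)$-form on $\Phi(N/P)$ given by
\[ \gamma_P(F_2\setminus P,\dots,F_q\setminus P)=\gamma(P,F_2,\dots,F_q). \]
It is a form because the linear functions $\lambda_\eta$ with $e_P\in\eta$ vanish on $e_P$.
We call $P$ a \newword{pole} if $\gamma_P\ne0$. By \eqref{R1}, a nonzero form of positive degree has a pole.
If a linear function $\ell$ satisfies $\ell(e_P)=0$, then $(\ell\wedge\gamma)(P,F_2,\dots)=-(\ell\wedge\gamma_P)(F_2\setminus P,\dots)$.
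In particular, if such an $\ell$ annihilates $\gamma$, then it annihilates $\gamma_P$.

A \newword{binomial} is a linear function $\ell=\mu z_a+\nu z_b$, where $\mu\nu\ne0$ and $\{a,b\}$ has rank $2$ in $N$. Its \newword{line} is the flat $\cl\{a,b\}$.
If the point $P$ is not on this line, then $\ell(e_P)=0$ and $\ell$ is also a binomial for $N/P$.

\begin{lemma}\label{PolesSpan}
Let $\gamma$ be a nonzero $q$-form on $\Phi(N)$ annihilated by a binomial $\ell=\mu z_a+\nu z_b$.
Then $q\ge1$, and the flat spanned by the poles of $\gamma$ contains the line $L$ of $\ell$.
\end{lemma}

\begin{proof}
Let $P_a$ be the point containing $a$. If $q=0$, then $(\ell\wedge\gamma)(P_a)=\mu\gamma\ne0$, a contradiction.
So $q\ge1$, and we use induction on $q$.

Suppose that some pole $P$ is not on $L$. Then $\gamma_P$ is annihilated by $\ell$, so its poles span $a$ and $b$ in $N/P$.
A pole of $\gamma_P$ has the form $F\setminus P$, where $F$ has rank $2$ and $\gamma(P,F,F_3,\dots,F_q)\ne0$ for some $F_3,\dots,F_q$.
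By \eqref{R2}, $F$ contains a second pole of $\gamma$, so $F$ is spanned by poles of $\gamma$. Hence the poles of $\gamma$ span $a$ and $b$.

Otherwise all poles are on $L$, and we are done if there are two of them.
Suppose that $P$ is the only pole. Then \eqref{R2} forces $q=1$, and \eqref{R1} gives $\gamma(L)=\gamma(P)\ne0$.
By symmetry we may assume $a\notin P$, so that $\gamma(P_a)=0$. Then
\[ (\ell\wedge\gamma)(P_a,L)=\ell(e_{P_a})\gamma(L)-\ell(e_L)\gamma(P_a)=\mu\gamma(P)\ne0, \]
a contradiction.
\end{proof}

\subsection{The dragon condition}
Let $(L_j)_{j\in J}$ be a finite family of rank $2$ flats. For $K\subseteq J$, let $L_K$ be the flat spanned by the $L_j$ with $j\in K$.
The family satisfies the \newword{dragon condition} if
\[ \rank L_K\ge|K|+1\quad\text{for every nonempty }K\subseteq J. \]
The name comes from Postnikov's dragon marriage condition \cite{Postnikov}. It is the condition for independence in a Dilworth truncation, which also plays a central part in \cite{BF}.

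Assume that the condition holds, and call a nonempty set $K$ \newword{tight} if $\rank L_K=|K|+1$. Singletons are tight. For tight sets $K$ and $K'$, submodularity gives
\[ \rank L_{K\cup K'}+\rank(L_K\cap L_{K'})\le|K|+|K'|+2. \]
Comparing this with the dragon condition, and using $L_{K\cap K'}\subseteq L_K\cap L_{K'}$, we get:
\begin{enumerate}
\item[(T1)] If $K\cap K'\ne\emptyset$, then $K\cup K'$ and $K\cap K'$ are tight, and $L_K\cap L_{K'}=L_{K\cap K'}$.
\item[(T2)] If $K\cap K'=\emptyset$ and $L_K\cap L_{K'}\ne\emptyset$, then $K\cup K'$ is tight and $L_K\cap L_{K'}$ is a point.
\end{enumerate}
We call the points arising in (T2) the \newword{junctions} of $J$.

\begin{lemma}\label{FewJunctions}
If $J$ is nonempty, it has at most $|J|-1$ junctions.
\end{lemma}

\begin{proof}
We use induction on $|J|$; the case $|J|=1$ is clear. Otherwise, let $K$ be maximal among the tight proper subsets of $J$.
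Let $P=L_{K_1}\cap L_{K_2}$ be a junction of $J$, with $K_1$ and $K_2$ tight and disjoint. Suppose that $P$ is not a junction of the subfamily $K$, nor of the subfamily $J\setminus K$.

We first claim that if $K_1$ meets $K$, then $K_1\subseteq K$.
If not, then $K\cup K_1=J$ by (T1) and maximality, so $K_2\subseteq K$.
Then $P\subseteq L_{K_1}\cap L_K=L_{K_1\cap K}$, so the tight sets $K_1\cap K$ and $K_2$ exhibit $P$ as a junction of $K$, a contradiction.
The same claim holds for $K_2$.

So, after relabelling, $K_1\subseteq K$ and $K_2\subseteq J\setminus K$. Now $P\subseteq L_K\cap L_{K_2}$, and (T2) and maximality give $K_2=J\setminus K$ and $P=L_K\cap L_{J\setminus K}$.
Thus there is at most one such $P$. The number of junctions of $J$ is therefore at most $(|K|-1)+(|J\setminus K|-1)+1=|J|-1$.
\end{proof}

\begin{prop}\label{NoForms}
Let $(\ell_j)_{j\in J}$ be binomials whose lines $L_j$ satisfy the dragon condition. If a nonzero $q$-form on $\Phi(N)$ is annihilated by every $\ell_j$, then $q\ge|J|$.
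\end{prop}

\begin{proof}
We use induction on $|J|$; the case $J=\emptyset$ is trivial. Let $\gamma$ be the form.
By Lemma~\ref{PolesSpan}, we have $q\ge1$, and the poles of $\gamma$ span a flat containing $L_J$. So there are at least $|J|+1$ poles.
By Lemma~\ref{FewJunctions}, some pole $P$ is not a junction.

Consider the tight sets $K$ with $P\subseteq L_K$. Any two of them meet, because $P$ is not a junction. By (T1), they are therefore closed under intersection.
So there is $j_0\in J$ lying in all of them; if there are no such sets, choose $j_0$ arbitrarily.
In particular, $P$ is not on $L_j$ for $j\ne j_0$. Thus these $\ell_j$ are binomials for $N/P$, and they annihilate $\gamma_P$.

Let $K\subseteq J\setminus\{j_0\}$ be nonempty. Contracting $P$ lowers the rank of $L_K$ only if $P\subseteq L_K$. In that case the rank drops by one, and $K$ is not tight.
So the dragon condition holds for $J\setminus\{j_0\}$ in $N/P$. By induction, $q-1\ge|J|-1$.
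\end{proof}

\section{The vanishing theorem}\label{VanishingSection}

\begin{theorem}\label{ConeVanishing}
Let $N$ be a loop-free matroid on $G$, and let $\pi:\RR^G\to W$ be a rational linear map.
Suppose that the linear functions factoring through $\pi$ include $k$ binomials whose lines satisfy the dragon condition.
Then, for every pointed rational polyhedral cone $C\subset W$,
\[ \widetilde H^{q-1}\big(\Berg(N)\setminus\pi^{-1}C\big)=0\qquad\text{for }0\le q<k. \]
\end{theorem}

\begin{proof}
We may assume $k\ge1$, so the dragon condition gives $k<\rank N$.
If the group is nonzero, Proposition~\ref{Harmonic} and Lemma~\ref{Coarsen} give a nonzero $q$-form on $\Phi(N)$ annihilated by the $k$ binomials.
This contradicts Proposition~\ref{NoForms}.
\end{proof}

\begin{remark}
Theorem~\ref{ConeVanishing} is similar in spirit to the theorem of Adiprasito and Bj\"orner \cite{AB} on the connectivity of a generic half-space in a Bergman fan.
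The difficulty here is that $\Berg(N)\cap\ker\pi$ need not lie on one side of any hyperplane, so $\pi^{-1}C$ cannot be treated as a small perturbation of a generic set.
In the analogy with algebraic geometry, this is the difference between Kawamata--Viehweg vanishing and Kodaira vanishing.
\end{remark}

We now apply this to the conormal fan. From here on, $\pi:Y_M\to V$ denotes the map $(z,w)\mapsto z+w$.

\begin{theorem}\label{ConormalVanishing}
Let $M$ be connected with $n\ge2$, and let $C\subset V$ be a nonempty pointed rational polyhedron.
Then $H^q(Y_M,Y_M\setminus\pi^{-1}C)=0$ for $q\ne n-2$.
\end{theorem}

\begin{proof}
For $q>n-2$ this holds because $\dim Y_M=n-2$.
For the other degrees, let $N=M\oplus M^\perp$, on two disjoint copies of $E$. Write the points of $\Berg(N)$ as $(z,w)\in\RR^E\times\RR^E$, and fix $o\in E$.
The functions $z_i+w_i$ with $i\in E\setminus\{o\}$ are binomials for $N$. For nonempty $K\subseteq E\setminus\{o\}$, their lines span a flat of rank
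\[ \rank_MK+\rank_{M^\perp}K=|K|+\rank_MK+\rank_M(E\setminus K)-r\ge|K|+1, \]
where the inequality holds because $M$ is connected.
So Theorem~\ref{ConeVanishing} applies, with $k=n-1$, to the addition map $\RR^E\times\RR^E\to\RR^E$.

Use the coordinate $o$ to identify $\RR^E$ with $V\times\RR$.
Then $\Berg(N)\cong Y_M\times\RR\times\RR$, where the last two coordinates are $s=z_o+w_o$ and $z_o$, and the addition map is $(y,s,z_o)\mapsto(\pi(y),s)$.
For a pointed rational polyhedral cone $C'\subset V\times\RR$, put
\[ U(C')=\{(y,s)\in Y_M\times\RR:(\pi(y),s)\notin C'\}. \]
We have just shown that $\widetilde H^j(U(C'))=0$ for $-1\le j\le n-3$.

Let $C_1$ be the closure of the cone over $C\times\{1\}$, and let $C_0=C_1\cap\{s=0\}$. Both are pointed.
The set $U(C_0)\setminus U(C_1)$ is closed in $U(C_0)$ and lies in the open subset $\{s>0\}$.
Excision and the rescaling $(y,s)\mapsto y/s$ identify $H^q(U(C_0),U(C_1))$ with $H^q(Y_M,Y_M\setminus\pi^{-1}C)$. So there is an exact sequence
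\[ \widetilde H^{q-1}(U(C_1))\longrightarrow H^q(Y_M,Y_M\setminus\pi^{-1}C)\longrightarrow\widetilde H^q(U(C_0)), \]
and its outer terms vanish for $0\le q\le n-3$.
\end{proof}

\section{The $g$-polynomial as an Euler characteristic}\label{EulerSection}

\subsection{Euler integration}
A \newword{polyhedral function} on a real vector space is a finite linear combination of indicator functions of closed convex polyhedra.
There is a unique linear functional $\int$ on such functions that takes the value $1$ on each nonempty polyhedron \cite[\S I.7]{Barvinok}.
We write $\eu(X)$ for the integral of the indicator function of $X$.
If $X$ is a finite union of closed polyhedra, then $\eu(X)$ is its usual Euler characteristic. A bounded open box of dimension $k$ has $\eu=(-1)^k$.
Fubini's theorem holds along linear maps, since it holds for a single polyhedron.

We call $v\in V$ \newword{generic} if it avoids a certain finite union of hyperplanes, determined by the arguments below. In particular, there are generic rational vectors.

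\subsection{Tautological classes}
Let $X_E$ be the permutahedral toric variety, whose fan is the braid fan in $V$.
Let $\mathcal S_M,\mathcal Q_M\in K(X_E)$ be the tautological classes of \cite{BEST}, and put $\Lambda_a(\xi)=\sum_ja^j\bigwedge^j\xi$.
For $M$ nonempty without loops or coloops, the $g$-polynomial is defined by
\begin{equation}\label{gDef}
\chi\big(\Lambda_a(\mathcal S_M)\,\Lambda_b(\mathcal Q_M^\vee)\big)=(-1)^{c(M)}g_M(ab-1).
\end{equation}
See \cite{FS}, where it is proved that the left hand side depends only on $ab$, and \cite[\S10]{BEST} for the passage from the Grassmannian to $X_E$.

For $z\in V$, let $X_z\subseteq X_E$ be the orbit closure corresponding to the cone that contains $z$ in its relative interior.
For $\xi\in K(X_E)$, put $\xi(z)=\chi(\xi|_{X_z})$. This function is the Grothendieck weight of $\xi$.
The next lemma is a case of Wang's product rule \cite{WangGW}; we include a short proof.

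\begin{lemma}\label{Product}
For generic $v$ and all $\xi,\xi'\in K(X_E)$, we have $\chi(\xi\xi')=\int_{z\in V}\xi(z)\,\xi'(z-v)$.
\end{lemma}

\begin{proof}
The group $K(X_E)$ is spanned by line bundles. It is even spanned by ample ones: if $L$ is ample then $1-L$ is nilpotent, so $L^{-1}$ is a polynomial in $L$.
We may thus assume that $\xi$ and $\xi'$ are ample line bundles, with lattice polytopes $\Pi,\Pi'\subset V^\vee$.
Write $\#$ for the number of lattice points, and $\Pi_z$ for the face of $\Pi$ maximizing $z$.
Then $\xi(z)=\#\Pi_z$ and $\chi(\xi\xi')=\#(\Pi+\Pi')$.

Fix $x\in V^\vee$. The vectors $z$ with $x\in\Pi_z+\Pi'_{z-v}$ are exactly the minimizers of the convex piecewise linear function
\[ z\longmapsto\max_{\Pi}z+\max_{\Pi'}(z-v)-x(z). \]
They form a closed convex polyhedron, which is nonempty exactly when $x\in\Pi+\Pi'$.
Summing over lattice points $x$ gives $\#(\Pi+\Pi')=\int_z\#(\Pi_z+\Pi'_{z-v})$.

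Since $v$ is generic, the cones containing $z$ and $z-v$ in their relative interiors together span $V$.
So the linear spaces parallel to $\Pi_z$ and $\Pi'_{z-v}$ meet only in $0$.
Both are spanned by roots $e_{\{i\}}-e_{\{j\}}$, and the roots form a totally unimodular system.
Hence each lattice point of $\Pi_z+\Pi'_{z-v}$ is uniquely a sum of lattice points of the two faces, and $\#(\Pi_z+\Pi'_{z-v})=\xi(z)\xi'(z-v)$.
\end{proof}

The following computation is also known; compare \cite{WangPos}.

\begin{lemma}\label{Weights}
If $\gr^z(M)$ has $k$ coloops and $l$ loops, then $\Lambda_a(\mathcal S_M)(z)=(1+a)^k$ and $\Lambda_b(\mathcal Q_M^\vee)(z)=(1+b)^l$.
\end{lemma}

\begin{proof}
The variety $X_z$ is a product of permutahedral varieties, one for each summand in the definition of $\gr^z(M)$.
On it, $\mathcal S_M$ and $\mathcal Q_M$ restrict to the sums of the pullbacks of the tautological classes of these summands \cite[Proposition 5.3]{BEST}.
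So it suffices to treat $z=0$, for an arbitrary matroid $M$.

Let $M'$ be obtained from $M$ by removing its loops and coloops, and let $E'$ be its ground set.
Then $\mathcal S_M$ is the sum of $k$ trivial line bundles and, if $E'\ne\emptyset$, the pullback of $\mathcal S_{M'}$ along the toric projection $X_E\to X_{E'}$.
This pullback preserves Euler characteristics.
Setting $b=0$ in \eqref{gDef} shows that $\chi(\Lambda_a(\mathcal S_{M'}))$ does not depend on $a$, so it equals $\chi(\mathcal O)=1$.
This proves the first formula. The second is proved in the same way.
\end{proof}

\subsection{Passing to the conormal fan}
Let $\sigma_I^\circ$ be the relative interior of $\sigma_I$. The cones $\sigma_I^\circ$ with $I\subsetneq E$ partition $V$.
The nonemptiness criterion in the next proof also appears in \cite[\S2]{WangPos}.

\begin{lemma}\label{LoopsLemma}
Let $N$ be a loop-free matroid on $E$, let $y\in V$, and let $I\subsetneq E$.
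Then $\eu\big(\PBerg(N)\cap(y+\sigma_I^\circ)\big)$ is $1$ if $I$ is the set of loops of $\gr^y(N)$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
Lift $y$ to $\RR^E$. The closed set $\PBerg(N)\cap(y+\sigma_I)$ is homeomorphic to
\[ T=\{w\in\Berg(N): w\ge y,\text{ and } w_j=y_j\text{ for }j\notin I\}. \]
Define $\widehat y\in\RR^E$ by $\{i:\widehat y_i\ge s\}=\cl_N\{i:y_i\ge s\}$ for all $s$.
This is the least element of $\Berg(N)$ that is $\ge y$, and $\widehat y_i>y_i$ exactly when $i$ is a loop of $\gr^y(N)$.
So $T$ is nonempty exactly when $I$ contains all these loops.
In that case $T$ contracts to $\widehat y$ by the homotopy
\[ w\longmapsto\min\big(w,\ \widehat y+s\,\|w-\widehat y\|_\infty\,e_E\big),\qquad 0\le s\le1, \]
and so $\eu(T)=1$. Since $\sigma_I=\bigsqcup_{I'\subseteq I}\sigma_{I'}^\circ$, the lemma follows by M\"obius inversion.
\end{proof}

\begin{prop}\label{EulerFormula}
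Let $M$ be nonempty without loops or coloops, and let $v$ be generic. Then
\[ g_M(t)=(-1)^{n-1+c(M)}\sum_{I\subsetneq E}\chi(Y_M,Y_M\setminus Z_I)\,t^{|I|}, \]
where $\chi$ denotes the topological Euler characteristic of the pair.
\end{prop}

\begin{proof}
Put $a=-t-1$ and $b=-1$ in \eqref{gDef}, so that $ab-1=t$.
By Lemma~\ref{Weights}, the function $\Lambda_{-1}(\mathcal Q_M^\vee)(z)$ is the indicator function of $\PBerg(M)$.
The coloops of $\gr^{z-v}(M)$ are the loops of $\gr^{v-z}(M^\perp)$. So Lemmas~\ref{Product} and~\ref{Weights} give
\[ (-1)^{c(M)}g_M(t)=\int_{z\in\PBerg(M)}(-t)^{\text{number of loops of }\gr^{v-z}(M^\perp)}. \]
Put $\psi_I(v)=\eu\big(\pi^{-1}(v+\sigma_I^\circ)\big)$.
We compute it by Fubini's theorem along $(z,w)\mapsto z$, using Lemma~\ref{LoopsLemma} with $N=M^\perp$ and $y=v-z$. This shows that
\[ (-1)^{c(M)}g_M(t)=\sum_{I\subsetneq E}\psi_I(v)(-t)^{|I|}. \]
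It remains to prove that
\begin{equation}\label{PairEuler}
\chi(Y_M,Y_M\setminus Z_I)=(-1)^{n-1-|I|}\psi_I(v).
\end{equation}

Choose $o\notin I$, identify $V$ with $\{u\in\RR^E:u_o=0\}$, and put $J=E\setminus(I\cup\{o\})$.
For $y\in Y_M$, let $\delta(y)$ be the distance in the maximum norm from $\pi(y)$ to $v+\sigma_I$. Its zero set is $Z_I$.
Subdivide $Y_M$ into a finite complex of closed polyhedra on which $\delta$ is affine.
For small $\varepsilon>0$, the sets $\{\delta>0\}$ and $\{\delta\ge\varepsilon\}$ meet the same polyhedra, and meet each in a convex set.
By the nerve theorem they are homotopy equivalent. Hence
\[ \chi(Y_M,Y_M\setminus Z_I)=\eu(Y_M)-\eu\{\delta\ge\varepsilon\}=\eu\{\delta<\varepsilon\}. \]
Now $\{\delta<\varepsilon\}$ is the disjoint union of the sets $\pi^{-1}(v'+\sigma_I^\circ)$, where $v'_i=v_i-\varepsilon$ for $i\in I$, and $(v'_j)_{j\in J}$ ranges over the open box $|v'_j-v_j|<\varepsilon$.
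By Fubini's theorem $\psi_I$ is a polyhedral function on $V$, so it is constant near the generic vector $v$.
Integrating over the box, which has dimension $n-1-|I|$, gives \eqref{PairEuler}.
\end{proof}

\section{Proofs of Theorems~\ref{Main}, \ref{Homological} and~\ref{Strong}}\label{ProofSection}

\begin{proof}[Proof of Theorem~\ref{Homological}]
For $I\subsetneq E$, the polyhedron $v+\sigma_I$ is pointed and rational, so the vanishing statement is a case of Theorem~\ref{ConormalVanishing}. It follows that
\[ \chi(Y_M,Y_M\setminus Z_I)=(-1)^n\dim H^{n-2}(Y_M,Y_M\setminus Z_I). \]
Substitute this into Proposition~\ref{EulerFormula}, with $c(M)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
If $M$ has a loop or coloop, then $g_M=0$. Otherwise $M$ is a direct sum of connected matroids with at least two elements each, and $g_M$ is the product of their $g$-polynomials. These have nonnegative coefficients by Theorem~\ref{Homological}.
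\end{proof}

\begin{example}
Let $M=\mathrm U_{2,4}$, so that $g_M(t)=2t+t^2$, and take $v_1<v_2<v_3<v_4$.
The fan $Y_M$ is the product of two tropical lines with four rays each. Its image $\pi(Y_M)$ is the set of vectors whose minimum is attained at least twice, so $Z_I$ is empty unless $1\in I$.
The set $Z_{\{1\}}$ consists of the two preimages of $(v_2,v_2,v_3,v_4)$, and contributes $2t$.
The set $Z_{\{1,2\}}$ is a tree with six legs, two of which end at the points of $Z_{\{1\}}$. So $\psi_{\{1,2\}}(v)=1-2=-1$, and this set contributes $t^2$.
Each of $Z_{\{1,3\}}$ and $Z_{\{1,4\}}$ is a pair of disjoint rays starting at $Z_{\{1\}}$, and contributes nothing.
\end{example}

For the remaining proofs we use a standard description of the relative groups.
Let $Z$ be a subcomplex of a locally finite simplicial complex $Y$.
The simplices of the barycentric subdivision are the chains of faces $\theta_0\subsetneq\cdots\subsetneq\theta_m$, and $Y\setminus Z$ deformation retracts onto the subcomplex of chains with $\theta_0\not\subseteq Z$.
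So the homology and cohomology of $(Y,Y\setminus Z)$ are computed using only the chains with $\theta_0\subseteq Z$.

\begin{proof}[Proof of Theorem~\ref{Strong}]
Triangulate $Y_M$, locally finitely, so that every $Z_I$ is a subcomplex. Here we include $I=E$, for which $Z_E=Y_M$.
Let $K_I^\bullet$ be the complex of barycentric cochains supported on chains with $\theta_0\subseteq Z_I$. It computes $H^\bullet(Y_M,Y_M\setminus Z_I)$.
If $I\subseteq I'$ then $K_I^\bullet\subseteq K_{I'}^\bullet$. With the usual alternating signs, these inclusions give a double complex
\begin{equation}\label{Double}
0\to K^\bullet_\emptyset\to\bigoplus_{|I|=1}K_I^\bullet\to\cdots\to\bigoplus_{|I|=n-1}K_I^\bullet\to K^\bullet_E\to0 .
\end{equation}
Fix a chain of faces, and let $I_0\subsetneq E$ be such that $\pi$ maps the barycenter of $\theta_0$ into $v+\sigma_{I_0}^\circ$.
Then $\theta_0\subseteq Z_I$ exactly when $I\supseteq I_0$.
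So this chain contributes to \eqref{Double} the complex of the Boolean interval $[I_0,E]$, which is exact because $I_0\ne E$.
Hence the total complex of \eqref{Double} is acyclic.

Now take the cohomology of each $K_I^\bullet$ first. By Theorem~\ref{Homological}, for $0\le i\le n-1$ the $i$-th term has cohomology only in degree $n-2$, where it is a vector space $G_i$ of dimension $g_i(M)$.
The last term has cohomology $\RR$, in degree $0$, since $Y_M$ is contractible.
In the spectral sequence, the only differential that can reach this copy of $\RR$ starts at $i=1$.
Therefore the complex $G_0\to G_1\to\cdots\to G_{n-1}$ has one-dimensional cohomology at $G_1$, and is exact elsewhere.

We have $G_0=0$, because $\dim Y_M<\dim V$ and so $Z_\emptyset$ is empty.
Let $p_{i-1}$ be the rank of the map $G_i\to G_{i+1}$, where $G_i=0$ for $i\geq n$. Then $g_1(M)=1+p_0$, and $g_i(M)=p_{i-2}+p_{i-1}$ for $i\ge2$.
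So we may take $p_M(t)=\sum_{i\ge0}p_it^i$.
\end{proof}

\begin{remark}
Theorem~\ref{Strong} cannot be improved to say that $g_M(t)/t$ is a nonnegative combination of powers of $1+t$.
The Fano matroid has $\beta=3$, and $\omega=3$ by the rank three formula of \cite{FSS}. Thus $p_M(t)=2+3t=-1+3(1+t)$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{fVector}]
Let $\Delta(N)$ be an interior face of dimension $n-i$. Then $N$ has $i$ components $N_1,\dots,N_i$.
It has no loops or coloops, since the loci in $\Delta(M)$ where a coordinate is $0$ or $1$ are proper faces. By Theorem~\ref{Strong},
\[ g_N(t)=t^i\prod_{j=1}^i\big(1+(1+t)p_{N_j}(t)\big)\in t^i+(1+t)\,\ZZ_{\ge0}[t]. \]
Summing over the interior faces and using \eqref{covaluative} gives the first claim.
Equality holds for all $i$ exactly when every component of every interior face has $g$-polynomial $t$.
Series-parallel matroids have this property. Conversely, it implies $\beta=1$, and a connected matroid on at least two elements with $\beta=1$ is series-parallel \cite{Brylawski}.
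\end{proof}

\section{Deletion and contraction}\label{DelConSection}

Since the groups in Theorem~\ref{Homological} lie in the top degree, a subcomplex of $Y_M$ gives a lower bound for their dimensions. We find such subcomplexes inside $Y_M$ by making the coordinate $v_e$ large.

\begin{proof}[Proof of Theorem~\ref{DelCon}]
Put $E'=E\setminus\{e\}$. Choose a generic rational vector $v'$ for the ground set $E'$, and let $v=(v',v_e)$ with $v_e$ large and rational; then $v$ is generic for $M$.
Fix $I\subsetneq E'$, and choose $o\in E'\setminus I$. We represent every vector modulo constants by the lift whose $o$-coordinate is zero.
We use homology, which has the same dimension as cohomology here.

Suppose that $M/e$ is connected. Write $Y'=Y_{M/e}$, and let $Z'\subseteq Y'$ be the set defined by $I$ and $v'$.
Let $k_1$ be the dimension of $H_{n-3}(Y',Y'\setminus Z')$.
Choose a compact subpolyhedron $B'\subseteq Y'$, independent of $v_e$, such that $H_{n-3}(B',B'\setminus Z')$ surjects onto this group.

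We have $(M/e)^\perp=M^\perp\setminus e$. For $w\in\Berg(M^\perp\setminus e)$, let $m(w)$ be the largest $s$ such that $e\in\cl_{M^\perp}\{j\in E':w_j\ge s\}$.
Equivalently, $m(w)=\max_C\min_{j\in C\setminus e}w_j$, where $C$ ranges over the circuits of $M^\perp$ containing $e$. So $m$ is continuous and piecewise linear.
The level sets of $(w,m(w))$ are the closures in $M^\perp$ of the level sets of $w$, so $(w,m(w))\in\Berg(M^\perp)$.
Also, if $z\in\Berg(M/e)$ and $z_e>\max_{j\in E'}z_j$, then $(z,z_e)\in\Berg(M)$.
Since $B'$ is compact, for large $v_e$ we therefore have a piecewise linear embedding
\[ \iota:B'\times[v_e-1,v_e+1]\to Y_M,\qquad \iota(z,w,s)=\big((z,\,s-m(w)),\ (w,\,m(w))\big). \]
It satisfies $\iota^{-1}(Z_I)=(B'\cap Z')\times\{v_e\}$. By the K\"unneth formula, its image $B_1$ has
\[ \dim H_{n-2}(B_1,B_1\setminus Z_I)\ge k_1. \]
If $M/e$ is not connected, put $B_1=\emptyset$ and $k_1=0$.

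Exchanging the roles of $M$ and $M^\perp$ gives in the same way a compact subpolyhedron $B_2\subseteq Y_M$ and a number $k_2$, associated with $M\setminus e$.
As $v_e$ grows, the coordinate $w_e$ stays bounded on $B_1$ and tends to infinity on $B_2$. So $B_1$ and $B_2$ are disjoint for large $v_e$.

Put $B=B_1\sqcup B_2$, and triangulate $Y_M$ so that $B$ and $Z_I$ are subcomplexes.
In the description of Section~\ref{ProofSection}, the chain complex of $(B,B\setminus Z_I)$ is a subcomplex of that of $(Y_M,Y_M\setminus Z_I)$, and both vanish above degree $n-2$.
So the induced map on $H_{n-2}$ is injective, and
\[ \dim H_{n-2}(Y_M,Y_M\setminus Z_I)\ge k_1+k_2. \]
One value of $v_e$ works for all of the finitely many $I\subsetneq E'$.
Multiplying by $t^{|I|}$, summing, and applying Theorem~\ref{Homological} to $M$ and to the connected minors proves the first claim.

Now let $N$ be a proper nonempty connected minor of $M$. If $N$ has one element then $g_N=0$, so assume that it has at least two.
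For $e\in E\setminus E(N)$, at least one of $M/e$ and $M\setminus e$ is connected and has $N$ as a minor \cite[Proposition 4.3.6]{Oxley}.
The second claim follows from the first by induction on $n$.
\end{proof}

\begin{remark}
Our proof of vanishing uses the Hodge index theorem, and so works only over $\RR$.
We do not know whether the spaces $Y_M\setminus Z_I$ have the homotopy type of wedges of spheres.
A shelling or matching argument proving this might also give an enumerative formula for $g_i(M)$.
\end{remark}

\end{document}
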